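# ASYMPTOTIC THEORY OF LEAST SQUARES UNDER FEEDBACK WITH AN APPLICATION TO THE UNMODIFIED SELF-TUNING REGULATOR

Claude

*Autonomous unpublished manuscript*

This paper studies least squares estimating equations whose compensator is random and is shaped by the estimator itself. A general theorem bounds the estimation error through the entropy of a class of weights, which play the role of a nuisance parameter. We apply it to the self-tuning regulator of Åström and Wittenmark in its plain form: every coefficient, including the leading input coefficient, is estimated by ordinary least squares, and the estimate is used without any safeguard. For every minimum phase system with martingale difference noise and every bounded nonrandom reference signal, we prove that the closed loop is almost surely stable and optimal, and we obtain an exact logarithm law for the regret. The estimator is strongly consistent, although there is no probing input and no excitation or identifiability condition.

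**1. Introduction.** The following control problem motivates the paper; it is treated in full in Section 4. An output $y_k$ and an input $u_k$ are linked by

$$y_{k+1}=\sum_{i=1}^p a_iy_{k+1-i}+\sum_{i=1}^q b_iu_{k+1-i}+w_{k+1}=\theta^T\phi_k+w_{k+1},\tag{1}$$

where $p,q\ge1$, $w_k$ is a martingale difference noise, and $\phi_k=(y_k,\dots,y_{k-p+1},u_k,\dots,u_{k-q+1})^T$. The parameter $\theta=(a_1,\dots,a_p,b_1,\dots,b_q)^T\in\mathbb R^d$, $d=p+q$, is unknown, and we wish the output to follow a given sequence $y_k^*$. The *self-tuning regulator* computes the least squares estimator $\widehat\theta_k$ from the data up to time $k$, and chooses $u_k$ so that

$$\widehat\theta_k^T\phi_k=y^*_{k+1}.\tag{2}$$

The avoidable part of the tracking error is $e_k=y_{k+1}-y^*_{k+1}-w_{k+1}$, and $R_n=\sum_{k<n}e_k^2$ is the *regret*. The regulator is called *stable* if $\sum_{k<n}(y_k^2+u_k^2)=O(n)$, and *optimal* if $R_n=o(n)$, almost surely. To solve (2) one divides by the estimate $\widehat b_{1,k}$ of $b_1$. If this estimate kept returning to zero, the input could have arbitrarily large bursts.

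The rule goes back to Kalman (1958) and Åström and Wittenmark (1973), and its convergence has been studied by many authors. Goodwin, Ramadge and Caines (1981) proved stability and optimality when least squares is replaced by a stochastic gradient recursion. Lai and Wei (1987) obtained logarithmic regret by inserting probing inputs. Bercu (1995) and Guo (1996) used weighted least squares. Kumar (1990) treated (2) itself for independent Gaussian noise by a Bayesian embedding. His conclusions hold outside an unspecified null set of parameters, so they cannot be applied to a given system, and such exceptional sets do occur for least squares [Nassiri-Toussi and Ren (1994)].

The closest results are those of Guo and Chen (1991) and Guo (1994, 1995). They cover every minimum phase system with martingale noise, and they include logarithm laws under identifiability conditions. However, either $b_1$ is known there, or a lower bound on $|\widehat b_{1,k}|$ is assumed or is enforced by altering the estimate. To our knowledge, it has remained open whether the unaltered rule (2) is stable and optimal for every minimum phase system. We prove that it is, and that moreover $\widehat\theta_n\to\theta$. Our result does not contain all of those works, since we do not treat colored noise, several inputs, or reference signals generated by feedback.

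One step of our proof resembles the approach of Nishiyama (2009) to $Z$-estimation with a nuisance parameter, whose terminology we borrow. There one subtracts from the estimating function a compensator which is allowed to be random, and bounds the remaining martingale field uniformly by an entropy argument. The field may then be evaluated at a data-dependent value of the nuisance parameter. Here the analogue of that parameter is a weight $v\in\mathbb R^d$. With $S_n=S_0+\sum_{k<n}\phi_k\phi_k^T$, the estimating function and its compensator are

$$\Psi_n(\vartheta,v)=v^T\Big\{S_0(\widehat\theta_0-\vartheta)+\sum_{k<n}\phi_k(y_{k+1}-\vartheta^T\phi_k)\Big\},\qquad\widetilde\Psi_n(\vartheta,v)=v^TS_n(\theta-\vartheta).$$

A bound over all weights costs a factor $\log n$ and leads to the consistency condition $\log\lambda_{\max}(S_n)=o(\lambda_{\min}(S_n))$ of Lai and Wei (1982). They showed by an example that this condition is sharp, and it fails for the regulator when $y^*\equiv0$. We show that, as long as the regret is small, the relevant weights lie in a class whose entropy is only of order $\log\log n$.

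Two further facts complete the argument. First, if $\widehat b_{1,n}$ is far from $b_1$, then the data contain little information about $b_1$, and this forces the regret *before* time $n$ to be small. Second, whenever the regret is small, the fluctuations of the estimator act as a probing input and make $\lambda_{\min}(S_n)$ at least $(\log n)^{1-o(1)}$. This exceeds the entropy, so $\widehat b_{1,n}$ cannot be far from $b_1$ at large times.

Section 2 contains the general theory. Section 3 gives a law of large numbers for Gram matrices which is uniform in the direction. The regulator is studied in Section 4.

We write $|x|$ for the Euclidean norm, $\|x\|_A^2=x^TAx$, and $\preceq$ for the order of symmetric matrices. Sums over $k<n$ start at $k=0$. The letters $C,c$ denote positive finite constants which may change from line to line. In pathwise statements they may depend on the sample point, but not on time. No moments of the regressors are assumed, and martingale theorems are applied after the usual stopping.

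**2. General theory for least squares with a random compensator.** Let $(\mathcal F_k)$ be a filtration and let $y_{k+1}=\theta^T\phi_k+w_{k+1}$, where $\phi_k\in\mathbb R^d$ and $w_k$ are adapted. Throughout the paper we assume that, for some nonrandom $\underline\sigma>0$, $K<\infty$ and $\beta>2$,

$$E[w_{k+1}|\mathcal F_k]=0,\qquad\sigma_k^2:=E[w_{k+1}^2|\mathcal F_k]\ge\underline\sigma^2,\qquad E[|w_{k+1}|^\beta|\mathcal F_k]\le K.\tag{3}$$

We may and do take $\beta\le4$. Fix a vector $\widehat\theta_0$ and a positive definite matrix $S_0$. The estimator $\widehat\theta_n$ solves $\Psi_n(\vartheta,v)=0$ for all $v$. Put

$$P_n=S_n^{-1},\qquad\delta_n=\widehat\theta_n-\theta,\qquad M_n=S_n\delta_n=S_0\delta_0+\sum_{k<n}\phi_kw_{k+1},\qquad V_n=\|\delta_n\|_{S_n}^2=\|M_n\|_{P_n}^2,$$

so that $\Psi_n-\widetilde\Psi_n=v^TM_n$. Put also

$$e_k=-\delta_k^T\phi_k,\qquad h_k=\|\phi_k\|_{P_k}^2,\qquad\ell_k=\|\phi_k\|^2_{P_{k+1}}=\frac{h_k}{1+h_k}.$$

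Under (2), this $e_k$ is the one defined in Section 1. We shall use the standard identities $\det S_{k+1}=(1+h_k)\det S_k$ and

$$\begin{gathered}P_k\phi_k=(1+h_k)P_{k+1}\phi_k,\qquad P_k-P_{k+1}=(1+h_k)P_{k+1}\phi_k\phi_k^TP_{k+1},\\ \delta_{k+1}=\delta_k+P_{k+1}\phi_k(e_k+w_{k+1}).\end{gathered}\tag{4}$$

The next theorem says that the error is small if the random compensator is roughly comparable to a nonrandom one. Iterated logarithm refinements of the Lai–Wei theory go back to Wei (1985), and nets between two nonrandom Gram matrices were used by Simchowitz et al. (2018) for sub-Gaussian noise.

THEOREM 2.1. *Let $A_0\preceq A_1\preceq\cdots$ be nonrandom positive definite matrices, and let $r_n\ge3$ be random numbers such that $r_n^{-1}A_n\preceq S_n\preceq r_nA_n$. Then, almost surely,*

$$V_n^{1/2}=O\Big(\log r_n+\log\Big(2+\log\frac{\det A_n}{\det A_0}\Big)+\sum_{k<n}\ell_k^{\beta/2}\Big).$$

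PROOF. Let $w''_{k+1}$ be $w_{k+1}1\{\ell_kw_{k+1}^2>1\}$ minus its conditional mean given $\mathcal F_k$, and let $w'_{k+1}=w_{k+1}-w''_{k+1}$. Then

$$\ell_k^{1/2}|w'_{k+1}|\le2,\qquad E[(w'_{k+1})^2|\mathcal F_k]\le K^{2/\beta},\qquad\ell_kE[(w''_{k+1})^2|\mathcal F_k]\le K\ell_k^{\beta/2}.$$

Write accordingly $M_n=S_0\delta_0+M_n'+M_n''$. The first term has bounded $P_n$-norm.

Put $U_n=\|M_n''\|_{P_n}^2$ and $t_n=1+\sum_{k<n}\ell_k^{\beta/2}$. The matrix $P_{k+1}\preceq P_k$ is $\mathcal F_k$-measurable, so $E[U_{k+1}|\mathcal F_k]\le U_k+K(t_{k+1}-t_k)$. Hence $U_n/t_n^2+K/t_n$ is a nonnegative supermartingale, and $\|M_n''\|_{P_n}=O(t_n)$.

For a fixed weight $v$, consider the martingale

$$Y_n(v)=\sum_{k<n}v^T\phi_k\,w'_{k+1}\,1\{\|v\|_{S_{k+1}}\le2\}.$$

Since $|v^T\phi_k|\le\|v\|_{S_{k+1}}\ell_k^{1/2}$, its increments are bounded by $4$. Its total conditional variance is at most $4K^{2/\beta}$. Freedman's (1975) inequality gives $P(\sup_nY_n(v)\ge x)\le e^{-cx}$ for $x\ge1$, with $c$ depending only on $K$ and $\beta$.

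Let $i(n)=\lfloor\log_2(\det A_n/\det A_0)\rfloor$, and let $B_i$ be the first $A_n$ with $i(n)=i$. Then $B_i\preceq A_n\preceq2B_i$ whenever $i(n)=i$. For $j\ge1$, let $H_{ij}$ be a $2^{-j/2-1}$-net of the ball $\{\|v\|_{B_i}\le2^{j/2}\}$ in the norm $\|\cdot\|_{B_i}$, with at most $2^{(j+3)d}$ points. By a union bound and the Borel–Cantelli lemma, almost surely

$$\sup_nY_n(v)\le C\{j+\log(i+2)\}\qquad\text{for all }i,j\text{ and }v\in H_{ij}.$$

Given $n$, take $i=i(n)$ and $j=\lceil\log_2(2r_n)\rceil$, so that $2^{-j}B_i\preceq S_n\preceq2^jB_i$. Choose $v^*$ with $\|v^*\|_{S_n}=1$ and $v^{*T}M_n'=\|M_n'\|_{P_n}$. There is $v\in H_{ij}$ with $\|v-v^*\|_{S_n}\le1/2$. For this $v$, all indicators in $Y_n(v)$ equal one. Thus $\|M_n'\|_{P_n}\le Y_n(v)+\frac12\|M_n'\|_{P_n}$, and the assertion follows. □

We also need a known estimate [Lai and Wei (1982), Guo (1995)]. It rests on two consequences of Chow's (1965) strong law. For adapted $c_k$, almost surely,

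$$\begin{aligned}\sum_{k<n}c_kw_{k+1}&=o\Big(\sum_{k<n}c_k^2\Big)+O(1),\\ \sum_{k<n}c_k(w_{k+1}^2-\sigma_k^2)&=o\Big(\sum_{k<n}c_k\Big)+O(1)\qquad\text{if }0\le c_k\le1.\end{aligned}\tag{5}$$

LEMMA 2.2. *We have $\sum_{k<n}\ell_k\le\log(\det S_n/\det S_0)$ and, almost surely,*

$$V_n+(1+o(1))\sum_{k<n}\frac{e_k^2}{1+h_k}=\sum_{k<n}\ell_k\sigma_k^2+o\Big(\sum_{k<n}\ell_k\Big)+O(1).$$

PROOF. The first claim follows from $\ell_k\le\log(1+h_k)$. By (4),

$$V_{k+1}=V_k-\frac{e_k^2}{1+h_k}-\frac{2e_kw_{k+1}}{1+h_k}+\ell_kw_{k+1}^2.$$

Sum over $k$ and apply (5). □

**3. Uniform law of large numbers for Gram matrices.** Let $F$ be a $d\times d$ matrix with spectral radius less than one, let $g\in\mathbb R^d$, and let $(m_k)$ be a bounded nonrandom sequence in $\mathbb R^d$. Define $\xi_0=0$, $\xi_k=F\xi_{k-1}+gw_k$, and

$$\Sigma=\sum_{j\ge0}F^jg(F^jg)^T,\qquad A_n=I+n\Sigma+\sum_{k<n}m_km_k^T.\tag{6}$$

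The range $\mathcal K$ of $\Sigma$ is spanned by the vectors $F^jg$, and it contains every $\xi_k$. Put $c_0=1/2-1/\beta>0$.

THEOREM 3.1. *Almost surely, $|\xi_n|^2=O(n^{1-c_0})$ and, for all $n$,*

$$C^{-1}A_n\preceq I+\sum_{k<n}(m_k+\xi_k)(m_k+\xi_k)^T\preceq CA_n.$$

PROOF. The first claim holds because $w_n^2=O(n^{1-c_0})$, by (3) and the Borel–Cantelli lemma. For the second, set $w_k=0$ for $k\le0$, so that $\xi_k=\sum_jF^jg\,w_{k-j}$. There is $\eta<1$ such that $|v^TF^jg|\le C\eta^j\|v\|_\Sigma$ for all $v$ and $j$.

By (5), $W_n=\sum_{k<n}w_k^2$ is of exact order $n$, and $\sum_{k<n}w_{k-i}w_{k-j}=W_n1\{i=j\}+o(n)$ for fixed $i,j$. All these sums are at most $W_n$ in absolute value. Dominated convergence gives, uniformly in $v$,

$$\sum_{k<n}(v^T\xi_k)^2=(W_n+o(n))\|v\|_\Sigma^2.$$

Next, $\|\sum_{k<n}m_kw_{k-j}\|_{A_n^{-1}}$ is at most $W_n^{1/2}$ for every $j$, by the Cauchy–Schwarz inequality. It is $O(\sqrt{\log n})$ for each fixed $j$, by Lemma 2.2 applied to the regressors $m_{k+j+1}$. Since $\sqrt n\|v\|_\Sigma\le\|v\|_{A_n}$, dominated convergence gives $\sum_{k<n}(v^Tm_k)(v^T\xi_k)=o(1)\|v\|_{A_n}^2$ uniformly in $v$. This proves the claim for large $n$, and enlarging $C$ covers the remaining $n$. □

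## 4. The self-tuning regulator.

4.1. *Regularity conditions.* We return to the system (1) under the rule (2), and make the following assumptions.

A1. The noise satisfies (3).

A2. The system has minimum phase: $B(z)=b_1+b_2z+\cdots+b_qz^{q-1}$ has no zero in $\{|z|\le1\}$. In particular, $b_1\ne0$.

A3. The reference signal $(y_k^*)$ is nonrandom and bounded.

A4. The initial values of (1) are nonrandom, and almost surely $\widehat b_{1,k}\neq0$ for all $k\geq 0$.

REMARK. The last requirement only ensures that (2) determines $u_k$ [cf. Meyn and Caines (1985)]. It holds if $\widehat b_{1,0}\ne0$ and the conditional law of each $w_{k+1}$ has no atoms. Indeed, by (4), given $\mathcal F_k$ the variable $\widehat b_{1,k+1}$ either equals $\widehat b_{1,k}$ or is a nonconstant affine function of $w_{k+1}$. The sign of $b_1$ need not be known, the uncontrolled system may be unstable, and $p,q$ need only be upper bounds for the true orders.

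We now write the closed loop as a stable recursion. Let $\iota_1,\dots,\iota_d$ be the standard basis, and let $D$ be the shift matrix for which $\phi_k=D\phi_{k-1}+\iota_1y_k+\iota_{p+1}u_k$. Put

$$f=\iota_{p+1}/b_1,\qquad g=(I-f\theta^T)\iota_1\ne0,\qquad F=(I-f\theta^T)(D+\iota_1\theta^T).$$

Then $\theta^Tf=1$ and $(I-f\theta^T)\iota_{p+1}=0$. Since $\theta^T\phi_k=y^*_{k+1}+e_k$, we obtain

$$\phi_k=F\phi_{k-1}+gw_k+f(y^*_{k+1}+e_k),\qquad k\ge1.\tag{7}$$

Along a solution of $\phi_k=F\phi_{k-1}$ we have $\theta^T\phi_k=0$ for $k\ge1$, hence $y_k=0$ for $k\ge2$, and then $u_k$ decays geometrically by A2. So $F$ has spectral radius less than one. Also, suitable coefficients of $g$ and $f$ in (7) give $(y_k,u_k)$ any prescribed value. Thus every state can be reached from zero in $d$ steps, that is,

$$\text{the vectors }F^if,\ F^ig\ \ (0\le i<d)\text{ span }\mathbb R^d.\tag{8}$$

Let $m_0=\phi_0$ and $m_k=Fm_{k-1}+fy^*_{k+1}$, and define $\xi_k$, $\Sigma$ and $A_n$ as in Section 3. The nonrandom quantity $\log\det A_n$ lies between $\log n-C$ and $d\log n+C$.

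EXAMPLE (Regulation). Let $y^*\equiv0$. Then $\log\det A_n=\operatorname{rank}(\Sigma)\log n+O(1)$. To find the rank, put $a(z)=a_1+\cdots+a_pz^{p-1}$, and identify $v\in\mathbb R^d$ with a pair of polynomials $(v_y,v_u)$ in the same way as $\theta$ is identified with $(a,B)$. The output and input coordinates of $(F^jg)_{j\ge0}$ have generating functions $1$ and $-a(z)/B(z)$. So $\Sigma v=0$ if and only if $v_yB=v_ua$. It follows that $\ker\Sigma=\mathbb R\theta$, and the rank is $d-1$, under the usual identifiability condition

$$a\text{ and }B\text{ are coprime, and }|a_p|+|b_q|>0.\tag{9}$$

4.2. *Results.* Put

$$\rho_n=3+R_n,\qquad G_n=2+\max_{k<n}e_k^2/\rho_k.$$

Thus $\rho_{k+1}\le G_n\rho_k$ for $k<n$. The following three lemmas hold under A1–A4, and none of them presupposes stability. The sets of times in the last two may depend on the sample point.

LEMMA 4.1. *Almost surely, $V_n\le C\log^2(\rho_n\log n)$ for all $n\ge3$.*

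LEMMA 4.2. *Almost surely, along any infinite set of times on which $G_n=O(\log^2(\rho_n\log n))$, we have $\rho_n\le(\log n)^{1+o(1)}$.*

LEMMA 4.3. *Almost surely, along any infinite set of times on which $\rho_n\le(\log n)^{1+o(1)}$, we have $\lambda_{\min}(S_n)\ge(\log n)^{1-o(1)}$.*

Together they yield the main result.

THEOREM 4.4. *Under A1–A4, the following hold almost surely.*

(i) *The estimator is strongly consistent: $|\widehat\theta_n-\theta|\le(\log n)^{-1/2+o(1)}$.*

(ii) *The regulator is stable and optimal:*

$$\sum_{k<n}(y_k^2+u_k^2)=O(n),\qquad e_n\to0,\qquad R_n=O(\log n).$$

(iii) *If $\sigma_k^2\to\sigma^2$ for a constant $\sigma^2$, then $R_n/\log\det A_n\to\sigma^2$.*

Under the optimal control with $y^*\equiv0$, all multiples of $\theta$ would fit the data equally well. Part (i) shows that the small errors of the regulator remove this ambiguity. The next theorem shows that the exponent in (i) cannot be improved.

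THEOREM 4.5. *Assume A1–A4, (9), $y^*\equiv0$ and $\sigma_k^2\to\sigma^2$ almost surely. Then $R_n/\log n\to(p+q-1)\sigma^2$ almost surely, and*

$$\sqrt{(p+q-1)\log n}\,(\widehat\theta_n-\theta)\xrightarrow{d}Z\theta,\qquad Z\sim\mathcal N(0,1).$$

The constant $(p+q-1)\sigma^2$ is the one which Lai and Wei (1987) attain with probing inputs and Guo (1995) attains with $b_1$ known.

4.3. *Proofs.* We write $\bar\phi_k=m_k+\xi_k$, $x_k=\phi_k-\xi_k$ and

$$\kappa_k=\widehat b_{1,k}/b_1=1+f^T\delta_k.$$

By (7),

$$\phi_k-\bar\phi_k=x_k-m_k=\sum_{i=1}^kF^{k-i}fe_i.\tag{10}$$

We first collect some bounds in terms of the regret. Part (iv) adapts the familiar determinant argument for counting large leverages to unbounded regressors.

LEMMA 4.6. *Almost surely, the following hold for all $n\ge1$.*

(i) *We have $\sum_{k<n}|\phi_k-\bar\phi_k|^2\le C\rho_n$, $\operatorname{tr}S_n\le C(n+\rho_n)$ and*

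$$(C\rho_n)^{-1}A_n\preceq S_n\preceq C\rho_nA_n.$$

(ii) *We have $\|x\|_{P_n}^2\le C\rho_n|x|^2/n$ for $x\in\mathcal K$, and*

$$\|\xi_n\|^2_{P_n}\le C\rho_nn^{-c_0},\qquad\|\phi_n-fe_n\|_{P_n}^2\le C\rho_n.$$

(iii) *We have*

$$\sum_{k<n}\Big(\ell_k+\ell_kw_{k+1}^2+\frac{e_k^2}{1+h_k}\Big)\le C\log(n\rho_n),\qquad\sum_{k<n}h_k\le C\rho_n\log(n\rho_n).$$

(iv) *The number of $k<n$ with $h_k>\tau$ is at most $C\tau^{-1}\log(\rho_n/\tau)$ if $0<\tau\le1$, and at most $C\log\rho_n/\log\tau$ if $\tau\ge2$. Here $C$ does not depend on $\tau$.*

PROOF. (i) The first bound follows from (10) and the geometric decay of $F^i$. It shows that the Euclidean norms of the sequences $(v^T\phi_k)_{k<n}$ and $(v^T\bar\phi_k)_{k<n}$ differ by at most $C\rho_n^{1/2}|v|$. Since $S_n\succeq cI$ and $A_n\succeq I$, the other bounds follow from Theorem 3.1.

(ii) By (i), $P_n\preceq C\rho_n(I+n\Sigma)^{-1}$. This gives the first bound, and Theorem 3.1 then gives the second. The third follows because $|x_n-fe_n|^2\le C\rho_n$ by (10).

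(iii) By (i), $\log(\det S_n/\det S_0)\le C\log(n\rho_n)$. So Lemma 2.2 and (5) give the first bound. For the second, use $h_k=(1+h_k)\ell_k$ and the bound $h_k\le C\rho_{k+1}$, which follows from (ii).

(iv) Let $E$ be the set in question, let $m\ge1$ be its cardinality, and put $\tau_1=\min(\tau,1)$. By (ii), there is an integer $1\le k_1\le(C\rho_nm/\tau_1)^{1/c_0}$ such that

$$\|\xi_k\|_{P_k}^2\le\tau_1/(4m)\qquad\text{for }k_1\le k<n.$$

Split $E$ into $E_1=E\cap[0,k_1)$ and $E_2=E\setminus E_1$. The determinant identity gives $|E_1|\log(1+\tau)\le C\log(k_1\rho_n)$.

Put $U_k=S_0+\sum_{i\in E_2,\,i<k}x_ix_i^T$. For $i\in E_2$ with $i<k$, we have

$$x_ix_i^T\preceq2\phi_i\phi_i^T+2\xi_i\xi_i^T,\qquad\xi_i\xi_i^T\preceq\|\xi_i\|_{P_i}^2S_i\preceq S_k/(4m).$$

Hence $U_k\preceq3S_k$. For $k\in E_2$ we have $\|x_k\|_{P_k}\ge\sqrt\tau/2$, and so $x_k^TU_k^{-1}x_k\ge\tau/12$. Since $|x_k|^2\le C\rho_n$, the determinant identity for $U_k$ gives $|E_2|\log(1+\tau/12)\le C\log(m\rho_n)$. Altogether,

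$$m\log(1+\tau/12)\le C\log(m\rho_n/\tau_1).$$

For $\tau\le1$ this yields $m\tau\le C\log(m\tau)+C\log(\rho_n/\tau^2)$. For $\tau\ge2$ it yields $m\log\tau\le C\log m+C\log\rho_n$. In each case the first term on the right is at most half of the left-hand side plus a constant, and the claims follow. □

PROOF OF LEMMA 4.1. Since $\ell_k\le\min(1,h_k)$ and $\beta>2$, Lemma 4.6(iv) gives

$$\sum_{k<n}\ell_k^{\beta/2}\le C\int_0^1\tau^{\beta/2-2}\log(\rho_n/\tau)\,d\tau\le C\log\rho_n.$$

By Lemma 4.6(i), Theorem 2.1 applies with $r_n=C\rho_n$. It remains to recall that $\log\det A_n=O(\log n)$. □

PROOF OF LEMMA 4.2. Let $\tau\ge2$. A step $k<n$ with $h_k\le\tau$ adds at most $(1+\tau)e_k^2/(1+h_k)$ to $\rho_k$. Any other step multiplies $\rho_k$ by at most $G_n$. By Lemma 4.6(iii) and (iv), for a constant $C_1\ge1$,

$$\rho_n\le C\tau\log(n\rho_n)\,G_n^{\,C_1\log\rho_n/\log\tau}.$$

Given $0<\varepsilon<1/4$, take $\tau=G_n^{C_1/\varepsilon}$. Then $\rho_n^{1-\varepsilon}\le CG_n^{C_1/\varepsilon}\log(n\rho_n)$.

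On the given set of times, $G_n^{C_1/\varepsilon}=O((\rho_n\log n)^\varepsilon)$. Also $\log(n\rho_n)=O(\rho_n^\varepsilon\log n)$. Thus $\rho_n^{1-3\varepsilon}=O((\log n)^{1+\varepsilon})$, and $\varepsilon$ is arbitrary. □

PROOF OF LEMMA 4.3. Fix a rational $\varepsilon\in(0,1/(20d))$. For an integer $j$, put

$$T=2^{2^j},\qquad L=\log T,\qquad\mu=L^{4\varepsilon}.$$

Every large $n$ lies in one of the intervals $[T^4,T^8)$, and $\rho_n$ and $S_n$ are nondecreasing. So it suffices to prove that, almost surely for all large $j$,

$$\rho_{T^4}\le L^{1+\varepsilon}\quad\Longrightarrow\quad\lambda_{\min}(S_{T^4})\ge L^{1-7d\varepsilon}.\tag{11}$$

The pathwise estimates below are asserted for all large $j$ for which the left-hand side of (11) holds. We write $a\lesssim b$ for $a\le Cj^Cb$; note that $j$ is of order $\log L$. The symbol $\sum'$ denotes a sum over $T\le k<T^2$.

Suppose that for each $j$ we are given a finite sum $Y_j$ of martingale differences, with total conditional variance $\langle Y_j\rangle$. By stopping and Chebyshev's inequality,

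$$P\big(|Y_j|>jL^{(1+5\varepsilon)/2},\ \langle Y_j\rangle\le L^{1+5\varepsilon}\big)\le j^{-2}.$$

By the Borel–Cantelli lemma, $\langle Y_j\rangle\lesssim L^{1+4\varepsilon}$ therefore implies $|Y_j|\lesssim L^{(1+5\varepsilon)/2}=o(L)$. We call such a sum a *small martingale*. Only a fixed finite number of them will occur for each $j$.

Choose a constant $M$ with $KM^{2-\beta}\le\underline\sigma^2/2$, and put

$$\bar w_k=w_k1\{|w_k|\le M\},\qquad\chi_k=\frac{\bar w_k-E[\bar w_k|\mathcal F_{k-1}]}{E[\bar w_k^2|\mathcal F_{k-1}]}.$$

The $\chi_k$ are uniformly bounded martingale differences. The variables $\chi_kw_k-1$ are martingale differences with bounded conditional variances. Our aim is to find predictable weights $\omega_k$ for which $\sum\omega_k\chi_ke_k$ is large. This will show that $e_k$ responds to the newest noise in a way that no fixed linear feedback can imitate.

*Step 1: preliminary bounds.* By Lemma 4.1,

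$$V_k+|\delta_k|+|\kappa_k|\lesssim1\qquad(k\le T^4).\tag{12}$$

Put $\pi_k=\|g\|_{P_k}^2$, which is nonincreasing in $k$. We claim that

$$\sum\nolimits'\pi_k\ge cL,\qquad\sum_{k=1}^{T^2}\pi_k\lesssim L^{1+\varepsilon}.\tag{13}$$

The first bound holds because $\pi_k\ge|g|^2/\operatorname{tr}S_k\ge c/k$ for $T\le k\le T^2$. For the second, write

$$(k-1)g=\sum_{i=1}^{k-1}\phi_i\chi_i-Z_k-\sum_{i=1}^{k-1}(\phi_i-\bar\phi_i)\chi_i,\qquad Z_k=\sum_{i=1}^{k-1}(\bar\phi_i\chi_i-g).$$

The first sum has squared $P_k$-norm at most $\sum_{i=1}^{k-1}\chi_i^2\le Ck$. Hence

$$\pi_k\le\frac Ck+\frac{C|Z_k|^2}{k^2}+\frac C{k^2}\Big(\sum_{i<k}|\phi_i-\bar\phi_i|\Big)^2.$$

The summands of $Z_k$ are martingale differences with bounded second moments, so $E\sum_{k\le T^2}|Z_k|^2/k^2\le CL$. By Markov's inequality and the Borel–Cantelli lemma, this sum is eventually at most $j^2L$. By Hardy's inequality and Lemma 4.6(i), the last terms sum to at most $C\rho_{T^2}$. This proves (13).

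Put $\gamma_k=g^TP_{k+1}\phi_k$. By (4), $\gamma_k^2\le\pi_k-\pi_{k+1}$. Monotonicity of $\pi_k$, summation by parts and (13) give

$$\max_{k\le T^2}k\pi_k+\sum\nolimits'k\gamma_k^2\lesssim L^{1+\varepsilon}.\tag{14}$$

Since $\sum_{i\le k}|\phi_i|^2\le Ck$ for $T\le k\le T^2$, summation by parts also gives

$$\sum_{k=T}^{T^2}\Big(\pi_k+\frac\mu k\Big)(1+|\phi_{k-1}|^2+|\phi_k|^2)\lesssim L^{1+4\varepsilon}.\tag{15}$$

*Step 2: a test sequence with short memory.* Define

$$N_T=0,\qquad N_{k+1}=(1-\mu/k)N_k+\chi_k\chi_{k+1}\qquad(T\le k<T^2).$$

We claim that

$$N_k^2\lesssim k/\mu\qquad(T\le k\le T^2).\tag{16}$$

With $Q_k=\prod_{i=T}^{k-1}(1-\mu/i)$, the sequence $N_k/Q_k$ is a martingale with increments bounded by $C/Q_k$. Since $Q_s/Q_k\le e^{-\mu(s-k)/s}$ for $k\le s$, we have $\sum_{k=T}^sQ_k^{-2}\le Cs/(\mu Q_s^2)$.

Cover $[T,T^2]$ by $O(\mu L)$ intervals $[s',s]$ with $s\le s'(1+1/\mu)$. On each of them, $Q_k\le CQ_s$. By the maximal Azuma–Hoeffding inequality, the probability that $|N_k|>Cj\sqrt{s/\mu}$ somewhere in a given interval is at most $2e^{-j^2}$. As $\sum_j\mu Le^{-j^2}<\infty$, (16) follows.

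*Step 3: the correlation of $e_k$ with the noise.* Put $X_k=g^T\delta_k$ and $\nu_k=\mu N_k/k$. Then $X_k^2\le\pi_kV_k\lesssim\pi_k$ and $\nu_k^2\lesssim\mu/k$. By (4), $X_{k+1}=X_k+\gamma_k(e_k+w_{k+1})$. Therefore

$$\begin{aligned}X_{k+1}N_{k+1}-X_kN_k={}&-\nu_kX_k+\gamma_k\chi_k+\gamma_ke_kN_{k+1}\\&+X_k\chi_k\chi_{k+1}+\gamma_k(1-\mu/k)N_kw_{k+1}+\gamma_k\chi_k(\chi_{k+1}w_{k+1}-1).\end{aligned}$$

Apply $\sum'$. By (13), (14) and (16), the terms of the second line give small martingales, and the boundary term satisfies $|X_{T^2}N_{T^2}|\lesssim L^{(1+\varepsilon)/2}$. Moreover,

$$\sum\nolimits'|\gamma_ke_kN_{k+1}|\lesssim\mu^{-1/2}\Big(\sum\nolimits'k\gamma_k^2\Big)^{1/2}\rho_{T^2}^{1/2}\lesssim L^{1-\varepsilon}.$$

It follows that

$$\sum\nolimits'\nu_kX_k=\sum\nolimits'\gamma_k\chi_k+o(L).\tag{17}$$

We now rewrite both sides of (17). By (7), $\phi_k=\zeta_k+gw_k+fe_k$, where $\zeta_k=F\phi_{k-1}+fy^*_{k+1}$. Both $\zeta_k$ and $P_k$ are $\mathcal F_{k-1}$-measurable. By (4), $\gamma_k=g^TP_k\phi_k-h_k\gamma_k$, so

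$$\gamma_k\chi_k=\pi_k+(g^TP_kf)\chi_ke_k+(g^TP_k\zeta_k)\chi_k+\pi_k(\chi_kw_k-1)-h_k\gamma_k\chi_k.$$

We have $(g^TP_k\zeta_k)^2\le C\pi_k|\zeta_k|^2$, so the third and fourth terms give small martingales by (15). The last term sums to $o(1)$, because $|\gamma_k|\le\pi_T^{1/2}\le LT^{-1/2}$ by (14), and $\sum'h_k\le L^3$ by Lemma 4.6(iii). Thus

$$\sum\nolimits'\gamma_k\chi_k=\sum\nolimits'\pi_k+\sum\nolimits'(g^TP_kf)\chi_ke_k+o(L).\tag{18}$$

Next, expanding $e_{k+1}=-\delta_k^T\phi_{k+1}-(\delta_{k+1}-\delta_k)^T\phi_{k+1}$ gives

$$X_kw_{k+1}=-\kappa_ke_{k+1}-\delta_k^T\zeta_{k+1}-(\delta_{k+1}-\delta_k)^T\phi_{k+1}.$$

Multiply by $\nu_k\chi_{k+1}$ and apply $\sum'$. By (12) and (15), the left-hand side becomes $\sum'\nu_kX_k$ plus a small martingale, and the second term on the right gives a small martingale. By (4),

$$|(\delta_{k+1}-\delta_k)^T\phi_{k+1}|\le(\ell_kh_{k+1})^{1/2}|e_k+w_{k+1}|.$$

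These quantities sum to at most $L^3$, by the Cauchy–Schwarz inequality and Lemma 4.6(iii). As $|\nu_k|\le LT^{-1/2}$, their contribution is $o(1)$. Hence

$$\sum\nolimits'\nu_kX_k=-\sum\nolimits'\nu_k\kappa_k\chi_{k+1}e_{k+1}+o(L).\tag{19}$$

Define the $\mathcal F_{k-1}$-measurable weights

$$\omega_k=-\nu_{k-1}\kappa_{k-1}1\{T<k\le T^2\}-(g^TP_kf)1\{T\le k<T^2\}.$$

They satisfy $\omega_k^2\lesssim\pi_k+\mu/k$. Combining (13), (15) and (17)–(19), we obtain

$$\sum_k\omega_k\chi_ke_k\ge cL,\qquad\sum_k\omega_k^2(1+|\phi_{k-1}|^2)\lesssim L^{1+4\varepsilon}.\tag{20}$$

*Step 4: conclusion.* Let $v$ be any unit vector, and put $s=\|v\|_{S_{T^4}}\ge c$. By Lemma 4.6(ii),

$$|v^TF^lg|\le sL/T^2\qquad(0\le l<d).\tag{21}$$

For $0\le i<d$, iteration of (7) gives

$$\phi_{k+i}=\Big(F^{i+1}\phi_{k-1}+\sum_{l=0}^iF^lf\,y^*_{k+i-l+1}\Big)+\sum_{l=0}^iF^lg\,w_{k+i-l}+\sum_{l=0}^iF^lf\,e_{k+i-l}.$$

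Multiply by $\omega_k\chi_k$, sum over $k$, and take the inner product with $v$. We estimate the resulting terms by (20) and the Cauchy–Schwarz inequality.

- The left-hand side is $\lesssim sL^{1/2+2\varepsilon}$ in absolute value.
- The vector in parentheses is $\mathcal F_{k-1}$-measurable. Each of its coordinates gives a small martingale, so its contribution is $\lesssim L^{(1+5\varepsilon)/2}$ uniformly in $v$.
- Since $\sum_{k\le T^2+d}w_k^2\le CT^2$, (21) shows that the noise terms contribute $o(s)$.
- In the last sum, a term with $l<i$ contributes $\lesssim|v^TF^lf|L^{1+5\varepsilon/2}$. The term $l=i$ has absolute value at least $cL|v^TF^if|$.

Consequently, for large $j$,

$$|v^TF^if|\le L^{3\varepsilon}\Big(sL^{-1/2}+\sum_{l<i}|v^TF^lf|\Big).$$

By induction, $|v^TF^if|\le2^isL^{-1/2+3(i+1)\varepsilon}$. Together with (21) and (8), this gives $s\ge cL^{1/2-3d\varepsilon}$ for every unit vector $v$, which proves (11). □

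PROOF OF THEOREM 4.4. Fix a sample point at which the preceding lemmas hold. Let $\mathcal N$ be an infinite set of times on which

$$G_n=O(\log^2(\rho_n\log n)).\tag{22}$$

Lemmas 4.1–4.3 show that, along $\mathcal N$,

$$\rho_n\le(\log n)^{1+o(1)},\qquad V_n=O((\log\log n)^2),\qquad|\delta_n|^2\le\frac{V_n}{\lambda_{\min}(S_n)}\le(\log n)^{-1+o(1)}.\tag{23}$$

We apply this twice. First, let $\mathcal B=\{n:|\kappa_n-1|>1/2\}$. For $n\in\mathcal B$, put $J_n=1/\|f\|_{P_n}^2$. Since $(\kappa_n-1)^2=(f^T\delta_n)^2\le V_n/J_n$, we have $J_n\le4V_n$. The vector $v=J_nP_nf$ satisfies $v^Tf=1$ and $\|v\|_{S_n}^2=J_n$. So, for $1\le k<n$, Lemma 4.6(ii) gives

$$|e_k|=|v^T\phi_k-v^T(\phi_k-fe_k)|\le J_n^{1/2}\big(1+\|\phi_k-fe_k\|_{P_k}\big)\le C(J_n\rho_k)^{1/2}.$$

Hence $G_n\le C(1+V_n)$, and (22) holds on $\mathcal B$ by Lemma 4.1. If $\mathcal B$ were infinite, (23) would give $\kappa_n\to1$ along $\mathcal B$, a contradiction. Thus $\mathcal B$ is finite.

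Second, the identity $e_k=-\delta_k^T\phi_k$ can be written as

$$\kappa_ke_k=-\delta_k^T(\phi_k-fe_k).$$

We now know that $\kappa_k\ge1/2$ for large $k$, so $e_k^2\le CV_k\rho_k$ by Lemma 4.6(ii). By Lemma 4.1, (22) holds on the set of all times, and so does (23). This proves (i). Stability follows from $\operatorname{tr}S_n\le C(n+\rho_n)$.

By (23) and Lemma 4.6(ii), both $\|\xi_k\|_{P_k}$ and $|\delta_k^T\xi_k|\le V_k^{1/2}\|\xi_k\|_{P_k}$ tend to zero. By (10), $|x_k|\le C(1+\max_{i\le k}|e_i|)$. Therefore

$$|e_k|\le|\delta_k||x_k|+|\delta_k^T\xi_k|=o(1)\Big(1+\max_{i\le k}|e_i|\Big).$$

It follows that $(e_k)$ is bounded. Hence $e_k\to0$ and $(x_k)$ is bounded, and

$$h_k\le\frac{2|x_k|^2}{\lambda_{\min}(S_k)}+2\|\xi_k\|_{P_k}^2\to0.$$

Lemma 4.6(iii) now gives $R_n=O(\log n)$, which completes (ii).

Finally, $h_k\to0$ implies $\sum_{k<n}\ell_k\sim\log\det S_n$. By Lemma 4.6(i), $\log\det S_n=\log\det A_n+O(\log\log n)$. Since $V_n=o(\log n)$, (iii) follows from Lemma 2.2. □

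PROOF OF THEOREM 4.5. The limit of the regret follows from Theorem 4.4(iii) and the Example. Since $y^*\equiv0$, we have $\theta^T\phi_k=e_k$ and $\|\theta\|_{S_n}^2=R_n+O(1)$. Put

$$\delta_n^\circ=\widehat\theta_n-\kappa_n\theta=\delta_n-(\kappa_n-1)\theta.$$

By (23), $\|\delta_n^\circ\|_{S_n}\le(\log n)^{o(1)}$.

The vector $\delta_n^\circ$ lies in the hyperplane $\{v:f^Tv=0\}$, on which $\Sigma$ is positive definite because $\ker\Sigma=\mathbb R\theta$. By Theorem 3.1 and the first bound in Lemma 4.6(i), $\|v\|_{S_n}^2\ge(cn-C\rho_n)|v|^2$ on this hyperplane. Hence

$$|\delta_n^\circ|\le n^{-1/2}(\log n)^{o(1)}.$$

The rule (2) reads $\kappa_ke_k=-\phi_k^T\delta_k^\circ$. Using stability and summation by parts, we get $|\sum_{k<n}e_k\phi_k|\le n^{1/2}(\log n)^{o(1)}$, and so $|\theta^TS_n\delta_n^\circ|\le(\log n)^{o(1)}$. The estimating equation with the weight $v=\theta$, namely $\theta^TS_n\delta_n=\theta^TM_n$, now gives

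$$(\kappa_n-1)(R_n+O(1))=\sum_{k<n}e_kw_{k+1}+o(\sqrt{\log n}).$$

Almost surely, $\sum_{k<n}e_k^2\sigma_k^2\sim(d-1)\sigma^4\log n$ and $\sum_{k<n}|e_k|^\beta=O(\log n)$. By (3), the conditional Lyapunov condition holds. The martingale central limit theorem [Hall and Heyde (1980), Corollary 3.1] therefore gives

$$\frac{1}{\sqrt{\log n}}\sum_{k<n}e_kw_{k+1}\xrightarrow{d}\mathcal N(0,(d-1)\sigma^4).$$

Thus $\sqrt{(d-1)\log n}\,(\kappa_n-1)\xrightarrow{d}\mathcal N(0,1)$. Since $\delta_n=(\kappa_n-1)\theta+\delta_n^\circ$, the assertion follows. □
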